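\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1:} {\it #2}\par}

\begin{document}

\title[Boundary regularity of stable solutions]{Boundary regularity of stable solutions up to dimension 9 without monotonicity or convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable solutions of $-\Delta u=f(u)$ with zero Dirichlet data in a bounded $C^1$ domain of $\R^n$, $n\le 9$, satisfy $\|u\|_{L^\infty}\le C\|u\|_{L^1}$ for {\it every nonnegative} $f$, with $C$ depending only on the domain. In nonconvex domains this was known for nondecreasing convex $f$ and $C^{1,1}$ boundaries, and it was an open problem whether the assumptions on $f$ could be relaxed.

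When $f$ is also nondecreasing we obtain global $C^\alpha$ and $W^{1,2+\gamma}$ estimates; these fail without monotonicity. In $C^{1,1}$ domains we bound the $C^\alpha$ norm of nonnegative stable solutions by their $W^{1,2}$ norm, with no sign or structural assumption on $f$. As a corollary, extremal solutions are bounded for $n\le9$ in $C^1$ domains, for all positive superlinear nonlinearities.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and let $f:\R\to\R$ be locally Lipschitz. We study solutions $u\in C^0(\overline\Omega)\cap C^2(\Omega)$ of
\begin{equation}\label{eq:P}
-\Delta u=f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
A solution is called \emph{stable} if
\[
\int_\Omega f'_-(u)\,\xi^2\le\int_\Omega|\nabla\xi|^2\qquad\text{for all }\xi\in C_c^\infty(\Omega),
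\]
where $f'_-(t):=\liminf_{h\to0}(f(t+h)-f(t))/h$.

Cabr\'e, Figalli, Ros-Oton, and Serra \cite[Theorem 1.2]{CFRS} proved that, if $f\ge0$, every stable solution $u\in C^2(B_1)$ of the equation in $B_1$ satisfies
\begin{equation}\label{eq:int}
\|\nabla u\|_{L^{2+\gamma}(B_{1/2})}\le C\|u\|_{L^1(B_1)},\qquad
\|u\|_{C^\alpha(\overline B_{1/2})}\le C\|u\|_{L^1(B_1)}\quad\text{if }n\le9,
\end{equation}
with dimensional $\gamma,\alpha,C>0$. The example $u=-2\log|x|$ shows that the range $n\le9$ is optimal. Without any sign condition on $f$, one has
\begin{equation}\label{eq:HZZ}
[u]_{C^\alpha(\overline B_{1/2})}\le C\|\nabla u\|_{L^2(B_1)}\qquad\text{if }n\le 9,
\end{equation}
again with dimensional constants. This is due to Peng, Zhang, and Zhou \cite{PZZ} for $n\le5$, and to Huang, Zhou, and Zou \cite[Theorem 1.2]{HZZ}, in a recent preprint, for $6\le n\le 9$.

Less is known at the boundary. For $n\le9$, global bounds for \eqref{eq:P} have been obtained:
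\begin{itemize}
\item for $f\ge0$ and $\Omega$ convex and $C^1$, by moving planes \cite[Corollary 1.4]{CFRS};
\item for $f\ge0$ nondecreasing and convex and $\Omega$ of class $C^3$ \cite[Theorem 1.5]{CFRS} (see \cite{C22} for a quantitative proof in half-balls);
\item for the same nonlinearities and $\Omega$ of class $C^{1,1}$, by Erneta \cite{E1,E2};
\item for extremal solutions, under a generalized convexity condition on $f$, by Kumagai \cite{K}.
\end{itemize}
The following question is raised by Cabr\'e in \cite[3.5.5]{C26}.

\medskip\noindent
\textbf{Open problem:} {\it Can the conditions $f\ge0$, $f'\ge0$, $f''\ge0$ be relaxed in the boundary estimates?}
\medskip

We show that all three can be removed, and we also lower the regularity of the domain.

\subsection{Main results}
The first theorem gives a global bound under the same hypothesis on $f$ as in \eqref{eq:int}.

\begin{theorem}\label{thm:A}
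Let $n\le9$, let $\Omega\subset\R^n$ be a bounded $C^1$ domain, and let $f$ be locally Lipschitz and nonnegative. Then every stable solution of \eqref{eq:P} satisfies
\[
\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^1(\Omega)},
\]
where $C$ depends only on $\Omega$.
\end{theorem}

The second contains \cite[Theorem 1.5]{CFRS}, with no convexity and with $C^1$ in place of $C^3$.

\begin{theorem}\label{thm:B}
Let $\Omega\subset\R^n$ be a bounded $C^1$ domain, and let $f$ be locally Lipschitz, nonnegative, and nondecreasing. Then every stable solution of \eqref{eq:P} satisfies
\[
\|\nabla u\|_{L^{2+\gamma}(\Omega)}\le C\|u\|_{L^1(\Omega)},\qquad
\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}\quad\text{if }n\le9,
\]
where $\gamma,\alpha>0$ are dimensional and $C$ depends only on $\Omega$.
\end{theorem}

The third allows arbitrary nonlinearities.

\begin{theorem}\label{thm:C}
Let $n\le9$, let $\Omega\subset\R^n$ be a bounded $C^{1,1}$ domain, and let $f$ be any locally Lipschitz function. Then every nonnegative stable solution of \eqref{eq:P} satisfies
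\[
\|u\|_{C^\alpha(\overline\Omega)}\le C\|\nabla u\|_{L^2(\Omega)},
\]
where $\alpha>0$ is dimensional and $C$ depends only on $\Omega$.
\end{theorem}

\begin{remark}
The solutions $u_k$ of \eqref{eq:P} with $f(t)=k^2(1-t)^+$ are stable, satisfy $0\le u_k\le1$, and tend to $1$ locally uniformly in $\Omega$. They are therefore unbounded in $W^{1,2}_0(\Omega)$ and in every $C^\alpha(\overline\Omega)$. Thus monotonicity cannot be dropped from Theorem \ref{thm:B}, and the right-hand side in Theorem \ref{thm:C} cannot be replaced even by $\|u\|_{L^\infty(\Omega)}$.
\end{remark}

Theorems \ref{thm:A} and \ref{thm:B} do not use \eqref{eq:HZZ}. In Theorem \ref{thm:C} it enters only to combine our boundary estimate, Proposition \ref{prop:C}, with the interior one. The authors of \cite{HZZ} announce, without statements, a forthcoming work on boundary regularity for sign-changing nonlinearities, which may overlap with Theorem \ref{thm:C}. We do not treat general Lipschitz domains or sign-changing solutions.

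\subsection{Application: extremal solutions}
Let $f\in C^1([0,\infty))$ be positive, with $f(t)/t\to\infty$ as $t\to\infty$, and consider \eqref{eq:P} with $\lambda f$ in place of $f$. By the method of sub- and supersolutions (see \cite{Dup}), there is $\lambda^\star\in(0,\infty)$ such that a minimal positive solution $u_\lambda$ exists for $0<\lambda<\lambda^\star$, and no bounded positive solution exists for $\lambda>\lambda^\star$. The $u_\lambda$ increase with $\lambda$. They are stable, since otherwise subtracting a small multiple of a first eigenfunction of a subdomain would give a smaller supersolution. None of this requires $f$ to be monotone.

Brezis \cite{Br} and Brezis--V\'azquez \cite{BV} asked about the regularity of $u^\star:=\lim_{\lambda\uparrow\lambda^\star}u_\lambda$ for convex nondecreasing $f$ in smooth domains, and this was settled in \cite{CFRS}. In $C^1$ domains the $u_\lambda$ are bounded in $L^1(\Omega)$ by \cite[Proposition B.1]{CFRS}. Hence Theorems \ref{thm:A} and \ref{thm:B} give:

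\begin{corollary}
Let $\Omega$ be a bounded $C^1$ domain and let $f\in C^1([0,\infty))$ be positive and superlinear. If $n\le9$, then $u^\star$ is bounded, and hence a classical solution. If $f$ is nondecreasing, then $u^\star\in W^{1,2+\gamma}_0(\Omega)$ in every dimension.
\end{corollary}

\subsection{Idea of the proofs}
As in \cite{CFRS}, stability tested with $(x\cdot\nabla u)|x|^{(2-n)/2}$ makes the radial derivative small compared with the gradient when $n\le9$. One then needs the opposite inequality. At the boundary, this is where \cite{CFRS} uses convexity.

We obtain it instead from a Pohozaev identity, with a divergence-free vector field that is homogeneous of degree $3-n$ (Lemma \ref{lem:cone}). The nonlinearity appears only through averages of its primitive $F(u)$ over thin conical layers near the boundary. The identity plays the role that the nonexistence of nonconstant harmonic maps on a hemisphere with constant boundary values plays in \cite{SU}; see \cite{BPV} for Pohozaev identities on hemispheres for power nonlinearities.

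Two difficulties remain. First, in a $C^1$ domain there is no regular tangent vector field. We use transversal fields and test functions that vanish whenever $\nabla u$ is almost vertical. These are truncated relatives of $|\nabla u|$, from \cite{SZ}, and of $|\nabla u|-u_n$, from \cite{CFRS}. They never see the boundary layer, whose energy can be arbitrarily large. Second, the averages of $F(u)$ need a sign. A stopping argument provides it at the scales where $u$ could be large.

For Theorem \ref{thm:C}, we prove the Sternberg--Zumbrun inequality up to a $C^{1,1}$ boundary for every $f$. This bounds Modica's function $|\nabla u|^2/2+F(u)$, see \cite{Mo}, in $W^{1,1}$ modulo constants, and prevents energy from concentrating at the boundary. The interior version of this $W^{1,1}$ bound is also used in \cite{HZZ}.

\subsection{Structure of the paper}
Section \ref{s:2} contains the identities common to all the proofs. In Section \ref{s:3} we estimate the nonvertical part of the gradient when $f\ge0$. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{s:4}, and Theorem \ref{thm:C} in Section \ref{s:5}. The appendix justifies the cut-offs at a rough boundary.

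\section{Test functions and Pohozaev identities}\label{s:2}

We write $x=(x',x_n)$, $r=|x|$, $\theta=x/r$, and
\[
u_r=\theta\cdot\nabla u,\qquad \nabla u=(\nabla'u,u_n),\qquad w=|\nabla u|,\qquad\nu=\nabla u/w,\qquad F(t)=\int_0^tf .
\]
Since $D^2u=0$ a.e.\ in $\{w=0\}$, integrands containing $\nu$ are taken to be zero there. We set $a^\pm=\max\{\pm a,0\}$. Unless stated otherwise, constants $C$ are dimensional.

From $\nabla u=w\nu$ and the symmetry of $D^2u$ we get
\begin{equation}\label{eq:polar}
\nabla w=D^2u\,\nu=\Delta u\,\nu+w\big(\partial_\nu\nu-(\dv\nu)\nu\big),\qquad |D^2u-\Delta u\,\nu\otimes\nu|\le Cw|D\nu|.
\end{equation}
By \cite[Lemma A.3]{CFRS}, $u\in W^{3,p}_{\rm loc}$ for all $p<\infty$ and $-\Delta\nabla u=f'_-(u)\nabla u$.

Suppose that $f\ge0$, $n\le9$, and $u\ge0$ is a stable solution near $\overline B_{2t}(x)$. The mean of $u$ on $B_{2t}(x)$ is at most $u(x)$, so \eqref{eq:int} gives
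\begin{equation}\label{eq:har}
\sup_{B_t(x)}u\le Cu(x),\qquad \int_{B_t(x)}w^2+t\int_{B_{t/2}(x)}f(u)w\le Ct^{n-2}u(x)^2.
\end{equation}
For the last term we used $\int_{B_{1/2}}w|\Delta u|\le C\int_{B_1}w^2$, from Step 1 of the proof of \cite[Proposition 2.4]{CFRS}. We refer to the first bound in \eqref{eq:har} as the Harnack inequality.

\begin{lemma}\label{lem:master}
Let $u$ be a stable solution in an open set $U$. Let $\psi(x,\nu)\in\R$ and $z(x,\nu)\in\R^n$ be Lipschitz on $U\times S^{n-1}$, with compact support, and satisfy $z\cdot\nu=\psi^2$. Then, evaluating at $\nu=\nu(x)$ and taking total derivatives in $x$,
\[
\int_Uw^2\big(D\nu:Dz-|\nabla\psi|^2\big)\le0.
\]
\end{lemma}

\begin{proof}
The functions $w\psi$ and $wz$ are Lipschitz, and $(w\psi)^2=\nabla u\cdot wz$. Hence
\[
\int D^2u:D(wz)=\int f'_-(u)(w\psi)^2\le\int|\nabla(w\psi)|^2.
\]
Using $z\cdot\nu=\psi^2$, we have
\begin{align*}
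D(w\nu):D(wz)&=|\nabla w|^2\psi^2+w\nabla w\cdot\nabla\psi^2+w^2D\nu:Dz,\\
|\nabla(w\psi)|^2&=|\nabla w|^2\psi^2+w\nabla w\cdot\nabla\psi^2+w^2|\nabla\psi|^2,
\end{align*}
and the result follows by subtraction.
\end{proof}

For a Lipschitz vector field $Z$, let $P[Z]:=DZ\,\nabla u\cdot\nabla u-\frac12w^2\dv Z$. If $Z$ has compact support in the domain, multiplying the equation by $Z\cdot\nabla u$ gives
\begin{equation}\label{eq:poh}
\int P[Z]=\int f(u)\,Z\cdot\nabla u=-\int(F(u)-c_0)\dv Z\qquad\text{for every }c_0\in\R.
\end{equation}
Given a smooth function $\varphi=\varphi(r)\ge0$, we set
\[
\omega:=r^{2-n}\varphi,\qquad\hat\omega:=r^{2-n}\big(r|\varphi'|+r^2|\varphi''|\big),\qquad a:=2\omega+r^{3-n}\varphi'.
\]
If $\beta=\beta(\theta)$ is Lipschitz, a direct computation gives
\begin{equation}\label{eq:rad}
\dv(\omega\beta x)=a\beta,\qquad P[\omega\beta x]=-(n-2)\beta\omega u_r^2+r\omega u_r\nabla\beta\cdot\nabla u+O(|\beta|\hat\omega w^2).
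\end{equation}
Finally, for $h>0$ we define
\[
K_h:=\{\theta_n>h\},\qquad L_h:=\{h<\theta_n<2h\},\qquad\chi_h:=\min\{1,(\theta_n/h-1)^+\}.
\]

\begin{lemma}\label{lem:cone}
Let $n\ge4$. There is a dimensional $h_0\in(0,\frac18]$ with the following property. Let $0<h\le h_0$, $c_0\in\R$, and $\varphi\in C^\infty_c(0,\infty)$, and let $-\Delta u=f(u)$ near the support of $\omega\chi_h$. Then
\begin{multline}\label{eq:cone}
\int\theta_n\chi_h\omega w^2+\frac1{2h}\int_{L_h}\omega w^2+\frac1h\int_{L_h}(F(u)-c_0)(1-\theta_n^2)\,a\\
\le C\int\chi_h\omega|u_r|w+\frac2h\int_{L_h}\omega|\nabla'u|^2+\frac Ch\int_{K_h}\hat\omega w^2.
\end{multline}
\end{lemma}

\begin{proof}
Let $Y:=ra\,(e_n-\theta_n\theta)+(n-1)r\omega\,\theta_n\theta$. Its two terms have divergence $-(n-1)a\theta_n$ and $(n-1)a\theta_n$, so $\dv Y=0$. Writing $Y=ra\,e_n+r\big((n-3)\omega-r^{3-n}\varphi'\big)\theta_n\theta$, we find
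\[
DY\,\nabla u\cdot\nabla u=(n-3)\,\omega\theta_n(w^2-u_r^2)+O(\omega|u_r|w+\hat\omega w^2).
\]
We apply \eqref{eq:poh} to $Z=\chi_hY$, for which $\dv Z=h^{-1}(1-\theta_n^2)\,a\,1_{L_h}$. In $L_h$ we have $\nabla\chi_h=(e_n+O(h))/(hr)$ and $Y=r\big(2\omega e_n+O(h\omega+\hat\omega)\big)$. Hence, in $L_h$,
\begin{align*}
P[Z]-\chi_hDY\,\nabla u\cdot\nabla u&=(Y\cdot\nabla u)(\nabla\chi_h\cdot\nabla u)-\tfrac12w^2\dv Z\\
&\ge\frac\omega h\big(w^2-2|\nabla'u|^2-Chw^2\big)-\frac Ch\hat\omega w^2,
\end{align*}
while the left-hand side vanishes outside $L_h$. It suffices to choose $h_0$ with $Ch_0\le\frac12$.
\end{proof}

\section{Boundary estimates for the nonvertical part of the gradient}\label{s:3}

From now on we work in the following local setting. Given a Lipschitz function $\Gamma:\R^{n-1}\to\R$ with $\Gamma(0)=0$, let
\[
D:=\{x_n>\Gamma(x')\},\qquad D_R:=D\cap B_R,\qquad d(x):=x_n-\Gamma(x').
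\]
We assume that
\begin{equation}\label{eq:H}
\begin{gathered}
u\in C^0(\overline D\cap B_{10})\cap C^2(D_{10})\text{ is a nonnegative stable solution}\\
\text{of }-\Delta u=f(u)\text{ in }D_{10},\text{ with }u=0\text{ on }\partial D\cap B_{10}.
\end{gathered}
\end{equation}
All integrals are taken inside $D$.

In this section $f\ge0$, $\tau\in(0,\frac18]$, and $\Lip\Gamma\le\ep:=\tau/n$. The constants $C$ do not depend on $\tau$. We define
\[
\rho:=|\nu-e_n|,\qquad\Psi:=(\rho-\tau)^+,\qquad V:=w\Psi,\qquad S^2:=w^2\Big(\frac\Psi\rho|D\nu|^2+|\nabla\Psi|^2\Big).
\]
Note that $V\le2w$ and $w\Psi|D\nu|\le2S$.

By Lemma \ref{lem:app}, both $w$ and $V/d$ belong to $L^2(D_R)$ for $R<10$. Therefore, if $\eta\in C^{0,1}_c(B_{10})$ and $\eta_k:=\eta\min\{1,(kd-1)^+\}$, then
\begin{equation}\label{eq:cut}
\int V^2|\nabla(\eta_k-\eta)|^2\to0\qquad\text{as }k\to\infty.
\end{equation}

\begin{lemma}\label{lem:tilt}
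Let $\eta,\mu\in C^{0,1}_c(B_{10})$ with $\mu\ge0$. Let $\ell$ be positive on the support of $\mu$, with $\Lip\ell\le\frac12$. Then
\begin{gather}
\int S^2\eta^2\le C\int V^2|\nabla\eta|^2,\label{eq:a}\\
\int_{\{d<\ell\}}\frac{V^2\mu}\ell\le C\int V\big(S\mu+V|\nabla\mu|\big),\label{eq:b}\\
\int_{\{d<\ell\}}\big((|\nabla'u|-\tau w)^+\big)^2\frac\mu\ell\le C\int_{\{d<\ell\}}\Big(V\big(S\mu+V|\nabla\mu|\big)+(\ep+\Lip\ell)\frac{V^2\mu}\ell\Big).\label{eq:c}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:cut} we may assume that $\eta$ and $\mu$ have compact support in $D_{10}$. Let $s:=\nu\cdot e_n$, so that $\rho^2=2-2s$ and $\nabla s=-\rho\nabla\rho$.

\step1{Proof of \eqref{eq:a}.}
Set $B:=2\Psi/\rho$ and $A:=\Psi^2+Bs=(2-\tau\rho)\Psi/\rho$. We use Lemma \ref{lem:master} with $\psi=\Psi\eta$ and $z=(A\nu-Be_n)\eta^2$. In $\{\rho>\tau\}$ we have $\nabla B=2\tau\rho^{-2}\nabla\rho$, and hence
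\[
D\nu:Dz-|\nabla\psi|^2=\eta^2\Big(A|D\nu|^2+\Big(\frac\tau\rho-\frac\Psi\rho\Big)|\nabla\rho|^2\Big)+\Psi\nabla\Psi\cdot\nabla\eta^2-\Psi^2|\nabla\eta|^2.
\]
Since $|\nabla\rho|\le|D\nu|$, $\rho\le2$, and $\Psi+\tau=\rho$, the factor of $\eta^2$ is at least
\[
\frac\Psi{2\rho}|D\nu|^2+\frac\tau\rho|\nabla\rho|^2\ge\frac{S^2}{4w^2}.
\]
Young's inequality gives \eqref{eq:a}.

\step2{Proof of \eqref{eq:b} and \eqref{eq:c}.}
Let $\Xi(x,\nu)$ be Lipschitz, with compact support in $x$, and satisfy $\Xi\cdot\nu\ge0$. Since $\Delta u\le0$, \eqref{eq:polar} gives $\nabla w\cdot\Xi\le Cw|D\nu||\Xi|$. Therefore
\[
0=\int\dv(w^2\Xi)\le\int w^2\big(\dv\Xi+C|D\nu||\Xi|\big).
\]
Let $\beta:=(1-d/\ell)^+$. In $\{d<\ell\}$ we have $\partial_n\beta\le-1/(2\ell)$ and $\nabla\beta=-(e_n+O(\ep+\Lip\ell))/\ell$.

The choice $\Xi=\Psi^2\mu\,(\beta e_n+s^-\nu)$ is admissible, because $\beta s+s^-\ge0$. The term in which $\beta$ is differentiated is $V^2\mu\,\partial_n\beta$, and all the others are bounded by $CV(S\mu+V|\nabla\mu|)$. This proves \eqref{eq:b}.

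The choice $\Xi=\Psi^2\mu\beta\,(e_n+s^-\nu)$ is also admissible, and it is supported in $\{d\le\ell\}$. It shows that $\int_{\{d<\ell\}}V^2(1-(s^-)^2)\mu/\ell$ is bounded by the right-hand side of \eqref{eq:c}. Finally,
\[
\big((|\nabla'u|-\tau w)^+\big)^2\le V^2\big(1-(s^-)^2\big).
\]
Indeed, $|\nabla'u|\le\rho w$ in general, while for $s<0$ we have $|\nabla'u|^2=(1-s^2)w^2$ and $\Psi\ge1$.
\end{proof}

In what follows we write $m(t):=u(te_n)$.

\begin{lemma}\label{lem:V}
If $n\le9$, then $t^{2-n}\int_{D_t}V^2\le Cm(t)^2$ for $0<t\le1$.
\end{lemma}

\begin{proof}
By scaling, let $t=1$. Given $1\le t_1<t_2\le2$, take a cut-off $\eta$ between $B_{t_1}$ and $B_{t_2}$. For constant $\ell$ and $\mu=\eta^2$, \eqref{eq:a} and \eqref{eq:b} give
\[
\int_{D_{t_1}\cap\{d<\ell\}}V^2\le\frac{C\ell}{t_2-t_1}\int_{D_{t_2}}V^2.
\]
By \eqref{eq:har} and a Harnack chain, $\int_{D_2\cap\{d\ge\ell\}}w^2\le C\ell^{-p}m(1)^2$ for some dimensional $p$. Taking $\ell$ to be a small multiple of $t_2-t_1$, we obtain
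\[
\int_{D_{t_1}}V^2\le\frac12\int_{D_{t_2}}V^2+C(t_2-t_1)^{-p}m(1)^2.
\]
The standard iteration lemma \cite[Chapter V, Lemma 3.1]{G} concludes the proof.
\end{proof}

\section{Boundary $L^\infty$ and $C^\alpha$ estimates for $f\ge0$: proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{s:4}

Given $\delta\in(0,h_0)$, we take
\[
\tau=\sigma:=\delta^2,\qquad\ep=\delta^2/n,\qquad\mathcal H:=\{2^j\delta:\ j\ge0,\ 2^j\delta\le h_0\}.
\]
For $h\in\mathcal H$, let $g_h(r)$ be the mean of $F(u)$ over $L_h\cap\partial B_r$ with respect to the weight $1-\theta_n^2$. The function
\[
G(r):=\min_{h\in\mathcal H}g_h(r)
\]
is continuous on $(0,1]$.

Let $n\le9$, $f\ge0$, and $\Sigma_t:=K_\delta\cap\{t/2<r<t\}$. By \eqref{eq:har} and a covering argument, $u$ is comparable to $m(t)$ in $\Sigma_t$, and
\begin{equation}\label{eq:bulk}
\int_{\Sigma_t}w^2+t\int_{\Sigma_t}|\nabla F(u)|\le C_\delta\,t^{n-2}m(t)^2.
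\end{equation}
The Poincar\'e and trace inequalities in $W^{1,1}(\Sigma_t)$ then give
\begin{equation}\label{eq:g}
\Big|g_h(r)-\frac1{|\Sigma_t|}\int_{\Sigma_t}F(u)\Big|\le C_\delta\frac{m(t)^2}{t^2}\qquad\text{for }r\in[t/2,t],\ h\in\mathcal H.
\end{equation}

The next estimate is the core of the paper.

\begin{proposition}\label{prop:core}
Let $4\le n\le9$. There are dimensional constants $\delta$ and $C$ such that the following holds. Assume \eqref{eq:H}, with $f\ge0$ and $\Lip\Gamma\le\ep$. Let $0<r_1<r_2\le1$ and $c_0\in\R$ be such that $G\ge c_0$ on $[r_1,r_2]$. Then, for $4r_1\le t\le r_2/8$,
\begin{equation}\label{eq:core}
|m(2t)-m(t)|^2\le C\Big(\frac{r_1}t\Big)^\sigma m(r_1)^2+C\Big(\frac t{r_2}\Big)^\sigma\Big(m(r_2)^2+r_2^2\big(G(r_2)-c_0\big)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta(r)$ be a smooth cut-off supported in $[r_1,r_2]$, equal to $1$ on $[2r_1,r_2/2]$, nondecreasing on $[r_1,2r_1]$, and with $r|\zeta'|+r^2|\zeta''|\le C$. Define
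\[
\varphi:=\frac{\zeta^2}{(r/t)^\sigma+(t/r)^\sigma},\qquad I:=\int\omega\big(w^21_{K_\delta}+V^2\big),\qquad J:=\int\chi_\delta\,\omega u_r^2.
\]
Then $J\le I<\infty$. In this proof $C$ is independent of $\delta$. The letter $E$ denotes any quantity bounded by a constant depending on $n$ and $\delta$ times the right-hand side of \eqref{eq:core}.

On $[2r_1,r_2/2]$ we have $\hat\omega\le C\sigma\omega$ and $|\nabla\sqrt\omega|=(\frac{n-2}2+O(\sigma))\sqrt\omega/r$. By \eqref{eq:bulk} and Lemma \ref{lem:V}, the integral of $(\omega+\hat\omega+r^2|\nabla\sqrt\omega|^2)(w^21_{K_\delta}+V^2)$ over the two annuli where $\zeta$ varies is of type $E$.

We shall prove that $I\le E$. This implies \eqref{eq:core}. Indeed, \eqref{eq:int} applied to $u$ minus constants and the Poincar\'e inequality give
\[
|m(2t)-m(t)|^2\le Ct^{2-n}\int_{K_{1/2}\cap\{t/2<r<4t\}}w^2\le CI.
\]

\step1{We show that, for $h\in\mathcal H$,}
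\begin{equation}\label{eq:s1}
\int r^2\omega S^2\le CI+E,\quad\int_{\{\theta_n\le2h\}}\omega V^2\le ChI+E,\quad\frac1h\int_{L_h}\omega|\nabla'u|^2\le C\sqrt h\,I+E.
\end{equation}

The first bound is \eqref{eq:a} with $\eta=r\sqrt\omega$. Now take $\mu=r\omega$ and $\ell=3hr$, and note that $d<\ell$ wherever $\theta_n\le2h$. By \eqref{eq:b} and Cauchy--Schwarz, $\int_{\{d<\ell\}}\omega V^2\le ChI+E$, which gives the second bound. Inserting this in \eqref{eq:c} yields
\[
\frac1h\int_{L_h}\omega\big((|\nabla'u|-\tau w)^+\big)^2\le C(hI+E)^{1/2}(I+E)^{1/2}+ChI+E.
\]
The third bound follows, since $\tau^2h^{-1}\int_{L_h}\omega w^2\le\delta^3I$.

\step2{We show that, if $\delta$ is small,}
\begin{equation}\label{eq:s2}
I\le CJ+E,\qquad\frac1\delta\int_{L_\delta}\omega w^2\le CI+E.
\end{equation}

We apply Lemma \ref{lem:cone} with $h\in\mathcal H$. The term containing $F$ is a positive bounded multiple of
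\[
\int_{r_1}^{r_2}a(r)\,(g_h(r)-c_0)\,r^{n-1}\,dr.
\]
On $[r_1,r_2/2]$ both $a=r^{2-n}(2\varphi+r\varphi')$ and $g_h-c_0$ are nonnegative. On $[r_2/2,r_2]$, \eqref{eq:g} gives $|g_h-G(r_2)|\le C_\delta m(r_2)^2/r_2^2$. Thus this term is at least $-E$. Using \eqref{eq:s1}, $\chi_h\le\chi_\delta$, and $\sigma/h\le\delta$, we get
\begin{equation}\label{eq:s2b}
\int\theta_n\chi_h\omega w^2+\frac1{2h}\int_{L_h}\omega w^2\le C\sqrt{IJ}+C\sqrt h\,I+E.
\end{equation}
In particular $\int_{L_h}\omega w^2\le ChI+E$, which contains the second bound in \eqref{eq:s2}. Summing over dyadic layers and using \eqref{eq:s1} and $V\le2w$, we find
\[
I\le5\int_{K_{2h}}\omega w^2+ChI+E\qquad\text{for all }h\in\mathcal H.
\]
Fix a dimensional $h_1\le h_0$ with $Ch_1\le\frac12$. Assume $\delta\le h_1$, and take $h\in\mathcal H\cap(h_1/2,h_1]$. Then $I\le C\int\theta_n\chi_\delta\omega w^2+E$. Now \eqref{eq:s2b} with $h=\delta$ gives $I\le C\sqrt{IJ}+C\sqrt\delta\,I+E$, and \eqref{eq:s2} follows.

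\step3{We show that}
\begin{equation}\label{eq:s3}
\frac{(n-2)(10-n)}4\,J\le C\delta^{1/4}I+E.
\end{equation}

Let $X:=x+4\tau re_n$, $\mathbf c:=X\cdot\nabla u$, and $\xi:=\mathbf c^-$. In $D$ we have $X\cdot e_n\ge3\tau r$ and $|X|\le\frac32r$. Where $\xi>0$ we have $X\cdot\nu<0$. At such points both $X\cdot e_n$ and $\xi/w$ are at most $X\cdot(e_n-\nu)\le\frac32r\rho$. Hence $\rho\ge2\tau$ there, and
\begin{equation}\label{eq:xi}
\xi\le3rV,\qquad\tau w\le V,\qquad w|D\nu|\le2S\qquad\text{in }\{\xi>0\}.
\end{equation}
For $\eta$ with compact support in $D_{10}$, stability tested with $\xi\eta$ gives
\[
-\int\eta^2\xi\,\big(\Delta\mathbf c+f'_-(u)\mathbf c\big)\le\int\xi^2|\nabla\eta|^2.
\]
Moreover, by \eqref{eq:polar},
\[
\Delta\mathbf c+f'_-(u)\mathbf c=2DX:D^2u+\Delta X\cdot\nabla u\le-(2-C\tau)f(u)+C\tau\big(w|D\nu|+w/r\big).
\]
Thanks to \eqref{eq:cut} and \eqref{eq:xi}, we may take $\eta=\sqrt\omega$. This yields
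\[
(2-C\tau)\int\omega\xi f(u)\le\int\xi^2|\nabla\sqrt\omega|^2+C\tau\int r\omega VS+C\tau\int_{\{\xi>0\}}\omega Vw.
\]
The last two terms are at most $C\delta I+E$ by \eqref{eq:s1}; in the last one we use $V\le 2w$ in $K_\delta$ and $\tau w\le V$ outside $K_\delta$. In the first term we use $\xi/r\le|u_r|+4\tau w$ in $K_{2\delta}$ and $\xi/r\le3V$ elsewhere. We obtain
\begin{equation}\label{eq:up}
(2-C\tau)\int\omega\xi f(u)\le\frac{(n-2)^2}4J+C\delta I+E.
\end{equation}

For a lower bound, note that $\xi\ge-\chi_\delta\mathbf c$ and $f\ge0$. By \eqref{eq:poh} and \eqref{eq:rad},
\[
\int\omega\xi f(u)\ge-\int P[\omega\chi_\delta X]\ge(n-2)J-\frac1\delta\int_{L_\delta}\omega|u_r|w-C\Big(\sigma+\frac\tau\delta\Big)I-E.
\]
In $L_\delta$ we have $|u_r|\le|\nabla'u|+2\delta w$. Hence \eqref{eq:s1}, \eqref{eq:s2}, and Cauchy--Schwarz give
\[
\frac1\delta\int_{L_\delta}\omega|u_r|w\le C\delta^{1/4}I+E.
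\]
Comparing with \eqref{eq:up}, we get \eqref{eq:s3}.

\step4{Conclusion.}
Since $4\le n\le9$, \eqref{eq:s2} and \eqref{eq:s3} give $I\le C\delta^{1/4}I+E$. Fixing $\delta$ small, we conclude that $I\le E$.
\end{proof}

From here to the end of the section, $\delta$ is the constant just chosen.

\begin{theorem}\label{thm:loc}
Let $n\le9$. There are dimensional constants $\ep,\sigma,C>0$ such that, if \eqref{eq:H} holds with $f\ge0$ and $\Lip\Gamma\le\ep$, then
\[
m(t)\le Cm(1)\qquad\text{for all }t\in(0,1].
\]
If $f$ is also nondecreasing, then $m(t)\le Ct^{\sigma/2}m(1)$.
\end{theorem}

\begin{proof}
Adding variables on which $u$ does not depend, we may assume that $n\ge4$. We may also assume that $u>0$ in $D_{10}$. Let $\mathcal C_r:=\overline K_\delta\cap\partial B_r$, $M:=\max_{\mathcal C_1}u$, and $c_0:=F(M)$. Consider the relatively open set
\[
\mathcal U:=\big\{r\in(0,1]:\ G(r)>c_0\ \text{ or }\ \min\nolimits_{\mathcal C_r}u>M\big\}.
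\]
Since $F$ is nondecreasing, $G\ge c_0$ on $\mathcal U$. For the same reason, $r\notin\mathcal U$ whenever $\max_{\mathcal C_r}u\le M$. This happens for $r=1$ and, by continuity of $u$ at the origin, for all small $r$. By the Harnack inequality, $m(r)\le Cm(1)$ for all $r\notin\mathcal U$.

Let now $t\in\mathcal U$, and let $(r_1,r_2)$ be its connected component. Then $r_1>0$ and $r_1,r_2\notin\mathcal U$. Hence
\[
m(r_1)+m(r_2)\le Cm(1),\qquad G\ge c_0\ \text{ on }[r_1,r_2],\qquad G(r_2)=c_0.
\]
If $t<4r_1$ or $t>r_2/8$, the Harnack inequality gives $m(t)\le Cm(1)$. Otherwise we apply \eqref{eq:core} at $t,2t,\dots,2^{k-1}t$, where $2^kt\in(r_2/8,r_2/4]$. Summing two geometric series, we get
\[
m(t)\le m(2^kt)+Cm(1)\le Cm(1).
\]

Assume now that $f$ is nondecreasing, so that $0\le F(u)\le uf(u)$. Testing the equation with a cut-off gives $\int_{\Sigma_1}f(u)\le Cm(1)$. Hence $G(1)\le Cm(1)^2$ by \eqref{eq:g}. We use \eqref{eq:core} with $c_0=0$ and $r_2=1$, and let $r_1\to0$. This gives $|m(2t)-m(t)|\le Ct^{\sigma/2}m(1)$ for $t\le\frac18$. Since $m(0)=0$, summation and the Harnack inequality finish the proof.
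\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Since $f\ge0$, we have $u\ge0$. As $\Omega$ is $C^1$, there is $R>0$, depending only on $\Omega$, with the following property. For each $y\in\partial\Omega$, a rigid motion and a dilation by $1/R$ bring us to \eqref{eq:H}, with $\Lip\Gamma\le\ep$, with $y$ at the origin, and with $e_n$ the inner normal at $y$. Every point at distance less than $R$ from $\partial\Omega$ has the form $te_n$, $t<1$, in one of these charts. By \eqref{eq:int}, both $m(1)$ and the values of $u$ at the remaining points are at most $C_\Omega\|u\|_{L^1(\Omega)}$. We conclude by Theorem \ref{thm:loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We treat the two estimates separately.

\step1{The H\"older estimate.}
Let $n\le9$. As in the previous proof, Theorem \ref{thm:loc} gives
\[
u(x)\le C_\Omega\dist(x,\partial\Omega)^{\sigma/2}\|u\|_{L^1(\Omega)}.
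\]
Take $\alpha$ smaller than $\sigma/2$ and than the exponent in \eqref{eq:int}. If $|x-y|<\frac12\dist(x,\partial\Omega)$, we estimate $u(x)-u(y)$ by \eqref{eq:int} rescaled. Otherwise we estimate $u(x)$ and $u(y)$ separately. In both cases $|u(x)-u(y)|\le C_\Omega|x-y|^\alpha\|u\|_{L^1(\Omega)}$.

\step2{The gradient estimate.}
Here $n$ is arbitrary, and we use Section \ref{s:3} with $\tau=\frac18$. Let $\eta$ be a cut-off between $B_1$ and $B_2$, and let $h>0$. By approximation, \eqref{eq:poh} holds for $Z=\eta^2\min\{d/h,1\}e_n$. With $c_0=0$ it gives
\[
\frac1h\int_{\{d<h\}}\eta^2\Big(u_n\nabla d\cdot\nabla u-\frac{w^2}2+F(u)\Big)\le C\int_{D_2}\big(w^2+F(u)\big).
\]
Since $F(u)\ge0$ and $|\nabla'u|\le V+\tau w$, the bracket on the left is at least $\frac14w^2-2V^2$. By \eqref{eq:a} and \eqref{eq:b}, $h^{-1}\int_{\{d<h\}}\eta^2V^2\le C\int_{D_2}w^2$. Moreover $\int_\Omega F(u)\le\int_\Omega uf(u)=\int_\Omega w^2$. Covering $\partial\Omega$, we deduce that
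\begin{equation}\label{eq:strip}
\int_{\{\dist(\cdot,\partial\Omega)<h\}}w^2\le C_\Omega h\int_\Omega w^2\qquad\text{for all }h>0.
\end{equation}
Choosing $h$ with $C_\Omega h=\frac12$ and using \eqref{eq:int}, we get $\|w\|_{L^2(\Omega)}\le C_\Omega\|u\|_{L^1(\Omega)}$.

Finally, let $B$ be a Whitney ball of $\Omega$, of radius $h$. For small $\gamma$, \eqref{eq:int} and the Poincar\'e inequality give $\int_Bw^{2+\gamma}\le Ch^{-n\gamma/2}(\int_{2B}w^2)^{1+\gamma/2}$. By \eqref{eq:strip}, the balls of radius comparable to $h$ contribute in total at most
\[
C_\Omega\,h^{1-(n-1)\gamma/2}\|w\|_{L^2(\Omega)}^{2+\gamma}.
\]
This is summable over dyadic $h$ when $\gamma<2/(n-1)$.
\end{proof}

\section{Boundary $C^\alpha$ estimate for arbitrary $f$: proof of Theorem \ref{thm:C}}\label{s:5}

\begin{proposition}\label{prop:C}
Let $n\le9$. There are dimensional constants $\sigma,C>0$ such that the following holds. Assume \eqref{eq:H}, where $f$ is any locally Lipschitz function, $\Gamma\in C^{1,1}$, $\nabla\Gamma(0)=0$, and $|D^2\Gamma|\le\sigma$. Then
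\[
\int_{D_1}r^{2-n-\sigma}w^2\le C\int_{D_2}w^2.
\]
\end{proposition}

\begin{proof}
We may assume that $n\ge4$. By elliptic regularity, $u\in W^{2,p}(D_R)$ for all $p<\infty$ and $R<10$. Let $\delta>0$ be small, let $\sigma:=\delta^6$, and let $\zeta(r)$ be a smooth cut-off between $B_1$ and $B_{3/2}$. In this proof we set
\[
\varphi:=r^{-\sigma}\zeta^2,\qquad I:=\int\omega w^2<\infty,\qquad J:=\int\omega u_r^2.
\]
Again $C$ is independent of $\delta$, and $E$ denotes any quantity bounded by $C_\delta\int_{D_2}w^2$. Since $w$ and $F(u)$ are bounded, cutting off $\varphi$ near the origin produces errors that vanish in the limit. We do so without further mention.

Let $N:=(-\nabla\Gamma,1)/\sqrt{1+|\nabla\Gamma|^2}$ and $X:=(x',\,x_n-\Gamma+x'\cdot\nabla\Gamma)$. Both fields are Lipschitz, and
\begin{equation}\label{eq:X}
|X-x|\le C\sigma r^2,\qquad|DX-{\rm Id}|\le C\sigma r.
\end{equation}
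On $\partial D$ we have $X\cdot N=0$ and, because $u\ge0$, $\nabla u=wN$. By Hardy's inequality, $|\nabla u-wN|/d$ and $(X\cdot\nabla u)/d$ are square integrable up to the boundary. Also, \eqref{eq:poh} holds for fields $Z$ that are tangent to $\partial D$.

Let $Q:=\frac12w^2+F(u)$. By \eqref{eq:polar},
\[
\nabla Q=w^2\big(\partial_\nu\nu-(\dv\nu)\nu\big)=\dv\big(w^2{\rm Id}-\nabla u\otimes\nabla u\big).
\]
The last matrix annihilates $N$ on $\partial D$. Hence, for \emph{every} $Y\in C^{0,1}_c(B_{10};\R^n)$,
\begin{equation}\label{eq:T}
-\int Y\cdot\nabla Q=\int\big(w^2\dv Y-DY\,\nabla u\cdot\nabla u\big).
\end{equation}

\step1{We show that, for all $\eta\in C^{0,1}_c(B_2)$,}
\begin{equation}\label{eq:SZ}
\int w^2|D\nu|^2\eta^2\le C\int w^2\big(|\nabla\eta|^2+\eta^2\big).
\end{equation}

Use Lemma \ref{lem:master} with $\psi=|\nu-N|\eta$ and $z=2(\nu-N)\eta^2$. Since $|\nabla|\nu-N||\le|D\nu|+|DN|$, Young's inequality gives
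\[
D\nu:Dz-|\nabla\psi|^2\ge\tfrac12\eta^2|D\nu|^2-C\big(\eta^2|DN|^2+|\nu-N|^2|\nabla\eta|^2\big).
\]
As $w|\nu-N|/d\in L^2$, the cut-off at $\partial D$ can be removed as in \eqref{eq:cut}. This proves \eqref{eq:SZ}.

Let $c_0$ be the mean of $Q$ over $D_{3/2}$, and let $q:=Q-c_0$. From \eqref{eq:SZ} and the Poincar\'e inequality,
\begin{equation}\label{eq:Q1}
\int r^2\omega w^2|D\nu|^2+\int r\omega|\nabla Q|\le CI+E,\qquad\int_{D_{3/2}}|q|\le E.
\end{equation}
Now integrate $\dv(|q|\omega X)$, noting that $\dv(\omega X)\ge\omega$ in $D_1$. Then integrate $\dv\big(|q|r\omega\min\{d/(4hr),1\}e_n\big)$. Neither produces a boundary term, and we obtain in turn
\begin{equation}\label{eq:Q2}
\int\omega|q|\le CI+E,\qquad\int_{\{\theta_n<3h\}}\omega|q|\le ChI+E\quad\text{for }\delta\le h\le h_0.
\end{equation}
In particular, $\int\omega|F(u)-c_0|\le CI+E$.

\step2{We show that $J\le C\sigma I+E$.}
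Use Lemma \ref{lem:master} with $\psi=s\eta$ and $z=s\eta^2X$, where now $s:=X\cdot\nu$. Since $X\cdot\partial_l\nu=\partial_ls-\nu\cdot\partial_lX$, this gives $\int\mathcal I[X]\le0$, where
\[
\mathcal I[X]:=w^2\Big(s\eta^2D\nu:DX-\sum_l(\nu\cdot\partial_lX)\,\partial_l(s\eta^2)-s^2|\nabla\eta|^2\Big).
\]
By \eqref{eq:SZ} and the fact that $ws/d\in L^2$, we may take $\eta=\sqrt\omega$. By \eqref{eq:X},
\[
\big|\mathcal I[X]-\mathcal I[x]\big|\le C\sigma w^2\big(\eta^2(1+r|D\nu|)+r^2|\nabla\eta|^2\big),
\]
and by \eqref{eq:Q1} the integral of the right-hand side is at most $C\sigma I+E$. On the other hand,
\[
\mathcal I[x]=-\omega(w^2+x\cdot\nabla Q)-r\omega'u_r^2-r^2u_r^2|\nabla\sqrt\omega|^2.
\]
Up to errors bounded by $C\sigma I+E$, the integrals of these three terms are $(n-2)J$, $(n-2)J$, and $-\frac14(n-2)^2J$. For the first one we used \eqref{eq:T} with $Y=\omega x$. Thus $\frac14(n-2)(10-n)J\le C\sigma I+E$.

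\step3{We show that, for $\delta\le h\le h_0$,}
\begin{equation}\label{eq:nc}
\int_{\{\theta_n\le2h\}}\omega w^2\le ChI+E,\qquad\frac1h\int_{L_h}\omega|\nabla'u|^2\le C\sqrt h\,I+E.
\end{equation}

Let $\beta=\beta(\theta_n)$ be Lipschitz, and apply \eqref{eq:poh} to the tangent field $\omega\beta X$. By Step 2, $\sqrt{IJ}\le C\delta^3I+E$. Hence \eqref{eq:rad}, \eqref{eq:X}, \eqref{eq:Q1}, and \eqref{eq:Q2} give
\begin{equation}\label{eq:F}
\Big|\int\omega\beta\,(F(u)-c_0)\Big|\le\|\beta\|_{C^{0,1}}\big(C\delta^3I+E\big).
\end{equation}
Choose $0\le\beta\le1$ with $\beta=1$ for $\theta_n\le2h$, $\beta=0$ for $\theta_n\ge3h$, and $\|\beta\|_{C^{0,1}}\le C/h$. Since $\frac12w^2=q-(F(u)-c_0)$, the first bound in \eqref{eq:nc} follows from \eqref{eq:Q2} and \eqref{eq:F}.

For the second, use \eqref{eq:T} with $Y=r\omega\,(2-\theta_n/h)^+e_n$. On its support $|\theta_n|\le2h$, and
\[
w^2\dv Y-DY\,\nabla u\cdot\nabla u=-\frac\omega h|\nabla'u|^2+O\big((\omega+\hat\omega)w^2\big).
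\]
By the first bound in \eqref{eq:nc}, \eqref{eq:Q1}, and Cauchy--Schwarz, $\int|Y||\nabla Q|\le C\sqrt h\,I+E$. The claim follows.

\step4{Conclusion.}
We average \eqref{eq:cone} over $h\in[\delta,2\delta]$. The average of $h^{-1}(1-\theta_n^2)1_{L_h}$ is a function of $\theta_n$ with $C^{0,1}$ norm at most $C\delta^{-2}$. Since $a=2\omega+O(\hat\omega)$, \eqref{eq:F} shows that the averaged term containing $F$ is at most $C\delta I+E$ in absolute value. Using Steps 2 and 3 on the right-hand side, we obtain
\[
\int_{K_{4\delta}}\theta_n\,\omega w^2\le C\sqrt\delta\,I+E.
\]
By \eqref{eq:nc}, there is a dimensional $h_1$ such that $I\le2\int_{K_{2h_1}}\omega w^2+E$ whenever $\delta\le h_1/2$. Therefore $I\le C\sqrt\delta\,I+E$, and fixing $\delta$ small gives $I\le E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
After a dilation depending only on $\Omega$, Proposition \ref{prop:C} applies at every $y\in\partial\Omega$. It gives
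\[
t^{2-n}\int_{\Omega\cap B_t(y)}w^2\le C_\Omega\,t^\sigma\int_\Omega w^2\qquad\text{for all }t>0.
\]
Let $x\in\Omega$ and $t=\dist(x,\partial\Omega)$. Taking $\alpha$ smaller than $\sigma/2$ and than the exponent in \eqref{eq:HZZ}, we deduce that
\[
[u]_{C^\alpha(\overline B_{t/2}(x))}\le C_\Omega\|\nabla u\|_{L^2(\Omega)}.
\]
Summing along the segment from $x$ to a nearest boundary point gives $u(x)\le C_\Omega t^\alpha\|\nabla u\|_{L^2(\Omega)}$. These two bounds imply the theorem, as in Step 1 of the proof of Theorem \ref{thm:B}.
\end{proof}

\appendix

\section{A technical lemma}

The next statement is only qualitative: the constants in its proof may depend on $u$, $f$, and $\tau$.

\begin{lemma}\label{lem:app}
Assume \eqref{eq:H}, with $\Lip\Gamma\le\ep=\tau/n$. Then $w$ and $V/d$ belong to $L^2(D_R)$ for every $R<10$.
\end{lemma}

\begin{proof}
Let $\eta\in C^\infty_c(B_{10})$. Testing the equation with $(u-t)^+\eta^2$ and letting $t\downarrow0$ shows that $w\eta\in L^2$.

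Let $e$ be one of the vectors $\ep e_n\pm e_i$, $i<n$. Then $D+he\subset D$ for $h>0$. Since $u\ge0$, the continuous function
\[
v_h:=h^{-1}\big(u-u(\cdot+he)\big)^+
\]
vanishes on $\partial D$. Near the support of $\eta$ and for small $h$, it is bounded in $L^2$ and satisfies $-\Delta v_h\le\Lambda v_h$ in $\{v_h>0\}$, where $\Lambda$ is a local Lipschitz constant of $f$. Testing with $(v_h-t)^+\eta^2$ and letting $t\downarrow0$, we see that $v_h\eta$ is bounded in $W^{1,2}_0(D)$ uniformly in $h$. Hardy's inequality on vertical lines and Fatou's lemma give $\eta\,(e\cdot\nabla u)^-/d\in L^2$.

Finally, $V$ is a Lipschitz function of $p=\nabla u$. It vanishes on the cone $\{|p_i|\le\ep p_n\text{ for all }i<n\}$, where $\rho\le\sqrt n\,\ep\le\tau$. For any $p$, the vector $p+\ep^{-1}\sum_e(e\cdot p)^-e_n$ belongs to this cone. Hence $V\le C\ep^{-1}\sum_e(e\cdot\nabla u)^-$, and the lemma follows.
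\end{proof}

\end{document}
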